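\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\adele}{\mathbb A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\bb}{\mathfrak b}
\newcommand{\oo}{\mathfrak o}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Mp}{\operatorname{Mp}}
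\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{Purity for comparisons of trace formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A comparison of (relative) trace formulas rests on the fundamental lemma, smooth transfer, and the compatibility of transfer with Fourier transform. A purity theorem for these statements is proved: in rank at least two, and under explicit hypotheses, a comparison that holds away from the nilpotent cone holds everywhere. The proof uses theta series and the asymptotics of Fourier coefficients of Hilbert modular forms. It gives a new fundamental lemma, for linear and unitary periods on $\SO(4r)$, and a proof of the non-standard fundamental lemma that makes no use of the Hitchin fibration.
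\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Comparison of trace formulas}

Let a reductive group $G$ act on a vector space $V$, preserving a non-degenerate quadratic form $Q$. The stack $V/G$ is the local model for the geometric side of the trace formula, where $V=\mathfrak g$, and of the relative trace formula of a symmetric space. Its \emph{rank} is the dimension of the affine quotient $V/\!/G$. Sakellaridis \cite{SaStacks,SaSelberg} has proposed to build a general relative trace formula from such models. He observes in \cite[\S 5]{SaSelberg} that the irregular terms of a comparison are always matched indirectly, and points to Poisson summation on $V$ as the property that matters.

Before two such formulas can be compared, one needs three statements over $p$-adic fields:
\begin{itemize}
\item \emph{the fundamental lemma}: the characteristic functions of the integral points have matching orbital integrals;
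\item \emph{smooth transfer}: every test function on either side has a match on the other;
\item \emph{Fourier compatibility}: matching is preserved by Fourier transform.
\end{itemize}
Away from the nilpotent cone, descent reduces the first two to smaller rank, so the difficulty sits at the cone. For endoscopy, Waldspurger \cite{WaTransfer} showed that the fundamental lemma implies Fourier compatibility, which implies smooth transfer. Kazhdan and Varshavsky \cite{KV} showed that Fourier compatibility implies the fundamental lemma. One statement still has to be proved first. This has been done through the Hitchin fibration \cite{Ngo,GWZ}, or through features of the example at hand, as in \cite{Guo,BP,Xiao,MaoWan}.

I will show that Poisson summation determines the \emph{regular} terms near the nilpotent cone too, so that no such first step is needed. The following is an informal version of Theorem \ref{main}.

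\begin{theorem*}
Consider a comparison of rank at least two, realized over a totally real field with definite quadratic forms, and with finitely many nilpotent orbits. Assume that the fundamental lemma and smooth transfer hold away from the nilpotent cone. Assume one of the conditions {\rm (P)}, {\rm (N)} of \S\ref{ssstatement}. Then the fundamental lemma and Fourier compatibility hold. So does smooth transfer, unless the nilpotent cone carries a distribution invariant under the Weil representation.
\end{theorem*}

Condition (P) asks that $\dim V$ be even, and that the orbital integrals of the basic function not vanish where a certain invariant is a unit. Condition (N) asks, essentially, that the nilpotent cone have no unitary exponents. No condition is imposed on stabilizers. The statements on Fourier transform and smooth transfer include ramified places and every residue characteristic. Since the hypotheses are statements in smaller rank, the theorem is the step of an induction which starts in rank one.

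I carry out this induction for two families. The first (Theorem \ref{newFL}) is the analog of the Guo--Jacquet comparison for the symmetric spaces $\SO(4r)/\GL(2r)$ and $\SO(4r)/\operatorname{U}(2r)$. As far as I know it is new. The second (Theorem \ref{nonstandard}) is the non-standard fundamental lemma and transfer. That result is due to Ng\^o \cite{Ngo} and Waldspurger \cite{WaTwisted}, and is included to show the strength of the general theorem.

The theorem has limits. It concerns the linear models, and does not treat the full Hecke algebra of the ambient group. It leaves open the case of odd $\dim V$ with unitary exponents. Definiteness excludes endoscopic data of order greater than two, and I have not written out the verification of the hypotheses for those of order two.

\subsection{Overview of the method}

With a harmonic polynomial times a Gaussian at infinity, the trace formula of $V/G$ is a holomorphic Hilbert cusp form. Its $n$-th Fourier coefficient is the sum of the orbital integrals on the quadric $Q=n$. If $n$ is a unit at a place, that quadric misses the nilpotent cone modulo the prime. So we know in advance that the two cusp forms have the same coefficients at all $S$-units $n$, for a finite set of places $S$.

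For eigenforms this would be nearly enough. The problem is to separate the eigenforms, since the matching of Hecke operators of $\SL_2$ is itself a case of the fundamental lemma. The way out is to read Hecke eigenvalues from \emph{exponents}, in the spirit of \cite{SaSelberg}. At a few auxiliary primes, use test functions supported near isotropic vectors, but off the nilpotent cone. These can be matched. As $n$ tends to zero at those primes, the Fourier coefficients are asymptotically finite, and their exponents are the Satake parameters. Extracting one exponent isolates one eigenform on both sides at once. Nothing is lost by removing the nilpotent cone, because its unitary exponents have bounded order, and Satake parameters usually do not.

Several ingredients are borrowed. The Weil representation, and induction over the locus where $Q$ is a unit, appear in Beuzart-Plessis's proof of the Jacquet--Rallis fundamental lemma \cite{BP}; there Fourier compatibility is an input. Gaussians and generating series with many vanishing coefficients are used by W.~Zhang \cite{Zhang}, in a setting with split places. The passage from the unit to the Hecke algebra is analogous to \cite{Hales}, and the use of asymptotics in place of Hecke operators to \cite{Labesse}. The argument of \S\ref{sstransfer} follows \cite{WaTransfer}.

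\subsection{Notational conventions}

Throughout, $k$ is totally real, and $\psi$ is a character of $\adele/k$ of the form $e^{2\pi i cx}$, $c>0$, at each real place. At a finite place, $\oo_v$, $\varpi$ and $q_v$ have their usual meaning.

The group $H$ is $\SL_2$ if the quadratic spaces have even dimension, and its double cover $\Mp_2$ otherwise. Its diagonal torus is $T$, and $n(x)$ is the upper unipotent element. An element $t\in T_v$ above $\diag(s,s^{-1})$ is identified with $s$ in expressions such as $|t|$. The character $\gamma$ of $T_v$ is trivial for $\SL_2$, and is the Weil character for $\Mp_2$. If $v$ is odd and $\psi_v$ is unramified, $K_v=\SL_2(\oo_v)$ is regarded as a subgroup of $H_v$, and
$$\tau_v=q_v\,\gamma(t)^{-1}\,t\in\CC[T_v]\qquad (t\mbox{ above }\varpi).$$

I use $\Phi$ for test functions, $f$ for orbital integrals, and $\varphi$ for modular forms.

\section{Orbital integrals, theta series, and exponents}

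\subsection{Local data}

Let $\bb$ be an affine space over $k$, with coordinates $b_1=Q,b_2,\dots,b_r$, where $r\ge2$. The multiplicative group acts on the coordinates with positive weights, and $Q$ has weight two. Let $\bb^\circ\subset\{Q\ne0\}$ be a non-empty, invariant, Zariski open subset.

At a finite place $v$, consider finitely many quadratic spaces $V^\alpha$, with isometric actions of reductive groups $G^\alpha$. In practice they are the pure inner forms of one pair. Put
$$\cS_v=\bigoplus_\alpha \cS(V^\alpha)_{G^\alpha(k_v)},$$
where the coinvariants may be twisted by a character of finite order. The group $H_v$ acts on $\cS_v$ by the Weil representation. Let $\cS_v^\times$ be the image of the functions which vanish on the nilpotent cones. It is $T_v$-stable, and the $n(x)$ act trivially on $\cS_v/\cS_v^\times$. A character $\chi$ of $k_v^\times$ is a \emph{nilpotent exponent} if $\gamma\chi|\cdot|$ occurs in $\cS_v/\cS_v^\times$.

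\begin{definition}
A \emph{local datum} is such a space $\cS_v$, with a linear map $O:\cS_v\to C^\infty(\bb^\circ(k_v))$ whose image contains $C_c^\infty(\bb^\circ(k_v))$, and such that
\begin{equation}\label{equiv}
O(n(x)\Phi)(b)=\psi(xQ(b))\,O(\Phi)(b),\qquad O(t\Phi)(b)=\nu_v(t)\,O(\Phi)(tb)
\end{equation}
for a character $\nu_v$ of $T_v$.
\end{definition}

The map $O$ stands for the regular orbital integrals, transfer factor included.

\subsection{Comparisons}

Let $\cA_\kappa$ be the space of holomorphic cusp forms on $H$ of weight $\kappa=(\kappa_w)_{w\mid\infty}$ and arbitrary level. The $\kappa_w$ will always be at least $3$, and congruent to each other modulo $2$. This is a semisimple admissible representation of $H(\adele_f)$. By strong approximation, a form is determined by its expansion $\sum_{n} a_n(\varphi)\mathbf q^n$, where $n$ runs over the totally positive elements of $k$.

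Fix finite sets $U\subset S$ of finite places. The finite places outside $S$ are called \emph{good}; they are assumed odd, with $\psi_v$ unramified. At $U$ the test functions will be frozen, to get rid of irregular or unstable terms.

\begin{definition}\label{comparison}
A \emph{comparison} consists of the following.
\begin{itemize}
\item For each finite $v\notin U$, two local data $(\cS_{i,v},O_i)$, $i=1,2$, with the same $\nu_v$.
\item For each good $v$, a $K_v$-fixed \emph{basic vector} $\Phi^0_{i,v}$. For every $b\in\bb^\circ(k)$ we require $O_i(\Phi_{i,v}^0)(b)=1$ for almost all $v$.
\item An open set $\Omega_U\subset\bb^\circ(k_U)$ which contains a point with $Q=1$, a non-empty open set $\Omega_\infty\subset\bb^\circ(k_\infty)$ on which $Q$ is totally positive, and a nowhere vanishing function $m$ on $\mathfrak B=\bb^\circ(k)\cap(\Omega_U\times\Omega_\infty)$.
\item A set $\cP$ of functions on $\mathfrak B$, each with a weight $\kappa(P)$, and a compact open subgroup $J_U\subset H_U$.
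\end{itemize}
These are subject to two conditions.
\begin{enumerate}
\item[(G1)] For $P\in\cP$ and $\Phi\in\bigotimes'_{v\notin U}\cS_{i,v}$, the series
\begin{equation}\label{theta}
\theta_i(P,\Phi)=\sum_{b\in\mathfrak B}m(b)P(b)\prod_{v\notin U}O_i(\Phi_v)(b)\;\mathbf q^{Q(b)}
\end{equation}
has finitely many non-zero terms for each power of $\mathbf q$, and defines an $H(\adele_f^U)$-equivariant map into $\cA_{\kappa(P)}^{J_U}$.
\item[(G2)] On any finite subset of $\mathfrak B$ where $Q$ is constant, the restrictions of the elements of $\cP$ span all functions.
\end{enumerate}
\end{definition}

We say that $\Phi_1,\Phi_2$ \emph{match} if $O_1(\Phi_1)=O_2(\Phi_2)$. The \emph{fundamental lemma} at a good place says that the basic vectors match. By weak approximation $\mathfrak B$ is dense in $\bb^\circ(k_v)$ for finite $v\notin U$, so matching can be tested on $\mathfrak B$.

\subsection{Theta series}\label{sstheta}

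The two conditions arise as follows. Let $V$ be totally positive definite over $k$, with $G(k_\infty)$ compact. Let $P=\prod_{w\mid\infty}P_w$, where $P_w$ is an invariant, homogeneous, harmonic polynomial on $V(k_w)$ of even degree at least $4$. For a character $\xi$ of $[G]=G(k)\backslash G(\adele)$ which is trivial at infinity, the map
\begin{equation}\label{thetaint}
\cS(V(\adele_f))\ni\Phi\longmapsto\int_{[G]}\sum_{x\in V(k)}P(x)\,\Phi(xg)\,\mathbf q^{Q(x)}\,\xi(g)\,dg
\end{equation}
is equivariant, with values in $\cA_\kappa$ for $\kappa_w=\frac12\dim V+\deg P_w$. This is the classical modularity of theta series. Condition (G1) says that the geometric expansions of two such trace formulas have the same volume factors $m(b)$.

\begin{lemma}\label{separate}
If $\dim V/\!/G\ge2$, these $P$ span all functions on any finite set of points of $(V/\!/G)(k)$ which come from $V(k_\infty)$, have the same non-zero value of $Q$, and are distinct modulo $\pm1$.
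\end{lemma}

\begin{proof}
It is enough to prove this for the $P_w$ at one real place. The points give distinct orbits of $\pm G(k_w)$ on a sphere, and these orbits have measure zero. A linear relation gives an even, invariant measure supported on them. By averaging, this measure is orthogonal to all spherical harmonics of degree at least $4$. It therefore has a polynomial density, so it is zero.
\end{proof}

This is where rank one is excluded, as it must be: the stacks $V/\operatorname{O}(V)$ look alike away from the nilpotent cone, but their basic functions depend on $\dim V$.

\subsection{Statement of the theorem}\label{ssstatement}

Consider the following conditions on a comparison, each at all good places.
\begin{enumerate}
\item[(U)] The basic vectors match on the set $|Q|=1$.
\item[(T)] $O_1(\cS_{1,v}^\times)=O_2(\cS_{2,v}^\times)$. This space is denoted by $\mathcal C_v$.
\item[(F)] The spaces $\cS_{i,v}/\cS_{i,v}^\times$ are finite-dimensional. There is an integer $e\ge1$, independent of $v$, such that $\chi^e$ is positive for every nilpotent exponent $\chi$.
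\item[(P)] $H=\SL_2$, and $O_1(\Phi_{1,v}^0)=O_2(\Phi_{2,v}^0)\ne0$ at every integral point of $\bb^\circ(k_v)$ where $b_r$ is a unit.
\item[(N)] No nilpotent exponent is unitary. An element of $\mathcal C_v$ which vanishes wherever $\val Q$ is even also vanishes wherever $|Q|$ is small enough.
\end{enumerate}

\begin{remark}\label{remarkhyp}
For symmetric spaces, with twisting characters of bounded order, (F) is automatic. There are finitely many nilpotent orbits, each with at most one equivariant distribution up to scalar. By the Jacobson--Morozov theorem, scaling by $t^2$ acts on that distribution by a positive number times a value of the twisting character.

The second half of (N) comes from descent. Near a non-zero semisimple point $x$, orbital integrals are constant along the fixed space of $G_x$ in the slice. That space contains $x$ and is non-degenerate for $Q$, so $dQ\ne0$ along it. Hence the values of $Q$ near zero can be varied freely without changing the orbital integral.
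\end{remark}

\begin{theorem}\label{main}
Let a comparison satisfy {\rm (U)}, and one of the following:
\begin{enumerate}
\item[\rm (a)] {\rm (T)}, {\rm (F)} and {\rm (P)};
\item[\rm (b)] {\rm (T)}, {\rm (F)} and {\rm (N)};
\item[\rm (c)] {\rm (P)}, and the fundamental lemma at the good places which split completely in some finite abelian extension $L/k$.
\end{enumerate}
Then:
\begin{enumerate}
\item The fundamental lemma holds at every good place.
\item At every finite $v\notin U$, the matching pairs form an $H_v$-stable subspace of $\cS_{1,v}\oplus\cS_{2,v}$. In particular, matching is preserved by Fourier transform, normalized by Weil indices.
\item Suppose that {\rm (T)} holds at a finite $v\notin U$, and that $\cS_{i,v}/\cS_{i,v}^\times$ has no non-zero $T_v$-invariant functional. Then every element of $\cS_{i,v}$ has a match.
\end{enumerate}
\end{theorem}

\section{The spectral side}

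\subsection{Near equivalence classes}

Write $\cA_\kappa=\bigoplus_\pi\cA^\pi$ for the decomposition into near equivalence classes, and $\varphi=\sum\varphi^\pi$ accordingly. I use the following known facts.
\begin{itemize}
\item For $\SL_2$, the elements of $\cA^\pi$ are restrictions of vectors in a single cuspidal representation $\tilde\pi$ of $\GL_2$, holomorphic of weight $\kappa$ and unique up to twist \cite{LL,Ra}. We take its central character to be of finite order.
\item For $\Mp_2$, the classes correspond injectively to holomorphic cuspidal representations $\tilde\pi$ of $\PGL_2$. All local components of $\cA^\pi$ lie in the local packets of $\tilde\pi$ \cite{WaShimura}.
\item The representation $\tilde\pi$ is tempered \cite{Blasius}, and has an irreducible $\ell$-adic Galois representation $\rho_\pi$ \cite{Taylor}.
\end{itemize}
In particular, at a good place $p$ the spherical Hecke algebra acts by a single character on the $K_p$-fixed vectors of $\cA^\pi$. If there are such vectors, this is the character of the principal series $I(\chi_p)$, for an unramified character with $\alpha_p=\chi_p(\varpi)$ of absolute value one. Call $p$ \emph{regular} for $\pi$ if, in addition, $\alpha_p^{2e}\ne1$. Then $I(\chi_p)$ is irreducible.

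\begin{lemma}\label{regular}
If $\pi'\ne\pi$ are classes in $\cA_\kappa$, there are infinitely many primes, regular for $\pi$, where their Hecke eigenvalues differ.
\end{lemma}

\begin{proof}
Let $\sigma$ be $\operatorname{Ad}^0\rho_\pi$ for $\SL_2$, and $\rho_\pi$ for $\Mp_2$. Define $\sigma'$ likewise. Their traces encode the Hecke eigenvalues. Let $k'$ be the CM field of $\tilde\pi$ if there is one, and $k'=k$ otherwise. The projective image of $\Gamma_{k'}$ under $\rho_\pi$ has connected Zariski closure: a one-dimensional torus in the first case, and $\PGL_2$ in the second. So the condition $\alpha^{2e}\ne1$ is dense in every component of the Zariski closure of $(\sigma\times\sigma')(\Gamma_{k'})$.

If the lemma fails, Chebotarev's theorem then gives $\sigma\simeq\sigma'$ on $\Gamma_{k'}$. If $k'\ne k$, then $\sigma$ contains an irreducible two-dimensional representation induced from $k'$, and so does $\sigma'$ by Frobenius reciprocity. The remaining character, in the case of $\SL_2$, is fixed by the determinant. So $\sigma\simeq\sigma'$ in all cases, a contradiction.
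\end{proof}

\subsection{Asymptotics of Fourier coefficients}

Let $\varphi\in\cA^\pi$ be $K_p$-fixed, and let $\val_pn\in\{0,1\}$. The Hecke relations say that $w(j)=a_n(\tau_p^j\varphi)$ satisfies
\begin{equation}\label{recursion}
\begin{aligned}
w(j+1)+w(j-1)&=(\alpha_p+\alpha_p^{-1})\,w(j)\qquad(j\ge1),\\
w(1)&=(\alpha_p+\alpha_p^{-1}+\epsilon_p)\,w(0).
\end{aligned}
\end{equation}
If $n$ is a unit, $\epsilon_p$ is $1$ for $\SL_2$ and $\pm q_p^{-1/2}$ for $\Mp_2$. Otherwise $\epsilon_p=0$. Thus $w$ is an exponential polynomial on $j\ge0$, with bases of absolute value one. At a regular prime the coefficient of $\alpha_p^j$ is
\begin{equation}\label{cfunction}
c_p\,w(0),\qquad c_p=\frac{\alpha_p+\epsilon_p}{\alpha_p-\alpha_p^{-1}}\ne0.
\end{equation}

Now let $\Sigma$ be a finite set of primes regular for $\pi$, and let $\varphi\in\cA_\kappa$ be arbitrary. By the theory of the Jacquet module, the function $t\mapsto a_n(t\varphi)$ on $T_\Sigma$ coincides with a unique $T_\Sigma$-finite function when all the $|t_p|$ are small. Let $\Lambda(\varphi)$ be the value at $t=1$ of its generalized eigencomponent for the character $\prod_p\gamma\chi_p|\cdot|$.

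\begin{proposition}\label{isolate}
Let $S'\supset S$ be finite, and let $n$ be a unit outside $S'$. Let $K=K_{S'}\prod_{v\notin S'}K_v$ be a compact open subgroup, and $\pi$ a class with non-zero $K$-fixed vectors. One can choose $\Sigma$, disjoint from $S'$ and regular for $\pi$, so that:
\begin{enumerate}
\item $\Lambda(\varphi)=\Lambda(\varphi^\pi)$ for every $\varphi\in\cA_\kappa$ fixed by the part $K^\Sigma$ of $K$ away from $\Sigma$;
\item if $\varphi$ is fixed by $K$, and the $R_p$ are polynomials, then
$$\Lambda\Big(\prod_{p\in\Sigma}R_p(\tau_p)\,\varphi\Big)=\prod_{p\in\Sigma}c_pR_p(\alpha_p)\cdot a_n(\varphi^\pi).$$
\end{enumerate}
\end{proposition}

\begin{proof}
Only finitely many classes have $K$-fixed vectors. By Lemma \ref{regular}, choose $\Sigma$ so that it distinguishes $\pi$ from each of the others.

Suppose that $\Lambda$ is non-zero on the $K^\Sigma$-fixed vectors of an irreducible summand of $\cA_\kappa$. For each $p\in\Sigma$, the Jacquet module of its local component contains $\chi_p$. That component is then the irreducible representation $I(\chi_p)$. Hence the summand has $K$-fixed vectors, with the Hecke eigenvalues of $\pi$ at $\Sigma$, and so it lies in $\cA^\pi$. This proves the first claim. The second follows from the first and \eqref{cfunction}.
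\end{proof}

Notice that the first claim puts no restriction on the level of $\varphi$ at $\Sigma$.

\subsection{The first coefficient}

In this subsection $H=\SL_2$, and $\varphi\in\cA_\kappa$ is fixed by $K_v$ for all $v$ outside a finite set $S'\supset S$.

\begin{lemma}\label{first}
Let $n$ be totally positive, with $n=s^2$ in $k_{S'}$. Regard $s$ as an element of $T_{S'}$. If $a_1(s\varphi^\pi)=0$, then $a_n(\varphi^\pi)=0$.
\end{lemma}

\begin{proof}
Extend $\varphi^\pi$ to a vector of $\tilde\pi$ which has weight $\kappa$ and is $K_v$-fixed outside $S'$. The $K_v$-fixed space of $\tilde\pi_v$ is at most a line, spanned by a twist of a spherical vector. So the Whittaker function factors as $W_{S'}W^{S'}$, with $W^{S'}(1)\ne0$. The hypothesis says that $W_{S'}(\diag(s,s^{-1}))=0$. Hence $W_{S'}(\diag(n,1))=0$, which gives the claim.
\end{proof}

\begin{lemma}\label{split}
Let $L/k$ be finite abelian. Suppose that $a_n(\varphi)=0$ for all totally positive integers $n$ whose prime factors split completely in $L$. Then $a_1(\varphi^\pi)=0$ for every $\pi$.
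\end{lemma}

\begin{proof}
Extend the finitely many non-zero $\varphi^\pi$ to $\GL_2$. Let $\mathfrak N$ be a common principal congruence level, divisible by the primes of $S'$. Let $L'$ be the compositum of $L$ and the narrow ray class field modulo $\mathfrak N$. The primes outside $\mathfrak N$ which split completely in $L'$ have totally positive generators congruent to $1$ modulo $\mathfrak N$. The central characters are trivial on these primes.

For $n$ a product of such generators, the hypothesis reads $\sum_\pi a_1(\varphi^\pi)\lambda_{\tilde\pi}(n)=0$, where $\lambda_{\tilde\pi}$ is the Hecke eigenvalue. The corresponding Hecke operators span an algebra, so it is enough to see that its characters $\lambda_{\tilde\pi}$ are distinct. If two of them agree, then $\operatorname{Hom}_{\Gamma_{L'}}(\rho_\pi,\rho_{\pi'})\ne0$. The abelian group $\operatorname{Gal}(L'/k)$ has an eigenvector in this space. So $\rho_{\pi'}$ is a twist of $\rho_\pi$, and $\pi=\pi'$.
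\end{proof}

\section{Proof of the theorem}

\subsection{Hecke operators on the quadric}

The main step is the following.

\begin{proposition}\label{hecke}
Assume {\rm (U)}, {\rm (T)} and {\rm (F)}. Let $v$ be good, and let $h$ belong to the spherical Hecke algebra of $H_v$. Then $h\Phi^0_{1,v}$ and $h\Phi^0_{2,v}$ match on the set $|Q|=1$.
\end{proposition}

\begin{proof}
Cutting $h\Phi_{2,v}^0$ off to $|Q|=1$ gives an element of $\cS_{2,v}^\times$. So by (T) there is $\Psi\in\cS_{1,v}$ which matches $h\Phi^0_{2,v}$ on $|Q|=1$. Put $D=h\Phi^0_{1,v}-\Psi$. Fix $b\in\mathfrak B$ such that $n=Q(b)$ is a unit at $v$. We must show that $O_1(D)(b)=0$.

Choose a finite set $S'\supset S\cup\{v\}$ outside which $n$ is a unit and the basic vectors have orbital integral $1$ at $b$. At the places of $S'\smallsetminus(U\cup\{v\})$, fix matching pairs whose orbital integrals do not vanish at $b$. Outside $S'$ use the basic vectors. Fix $P\in\cP$, and write $\theta_i[\Xi]$ for the form \eqref{theta} with these data and with $\Xi$ at $v$.

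Let $K$ be a level as in Proposition \ref{isolate} which fixes $\theta_1[\Psi]$, the $\theta_i[\Phi^0_{i,v}]$ and the $\theta_i[h\Phi^0_{i,v}]$. Fix a class $\pi$ with $K$-fixed vectors, and take $\Sigma$ and $\Lambda$ from that proposition.

For $p\in\Sigma$, let $R_p$ be the characteristic polynomial of $\tau_p$ on $\cS_{1,p}/\cS^\times_{1,p}$. Its roots of absolute value one are $e$-th roots of unity by (F), so
$$R_p(\alpha_p)\ne0.$$
The vector $R_p(\tau_p)\Phi^0_{1,p}$ lies in $\cS_{1,p}^\times$, so by (T) it has a match in $\cS_{2,p}$. Let $\theta_i^\Sigma[\Xi]$ denote the forms obtained by using these matching pairs at $\Sigma$ instead of the basic vectors.

Suppose that $\Xi_1,\Xi_2$ match on $|Q|=1$. By \eqref{equiv}, \eqref{theta} and (U), we have
$$a_n(t\,\theta_1^\Sigma[\Xi_1])=a_n(t\,\theta_2^\Sigma[\Xi_2])\qquad\mbox{for all }t\in T_\Sigma.$$
Hence $\Lambda(\theta_1^\Sigma[\Xi_1])=\Lambda(\theta_2^\Sigma[\Xi_2])$. This applies to the pairs $(\Psi,h\Phi^0_{2,v})$ and $(\Phi^0_{1,v},\Phi^0_{2,v})$.

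All of these forms are $K^\Sigma$-fixed, so $\Lambda$ sees only their $\pi$-components. Let $\lambda$ be the scalar by which $h$ acts on the $K_v$-fixed vectors of $\cA^\pi$, or any scalar if there are none. Then
\begin{align*}
\Lambda(\theta_1^\Sigma[\Psi])&=\Lambda(\theta_2^\Sigma[h\Phi^0_{2,v}])=\lambda\,\Lambda(\theta_2^\Sigma[\Phi^0_{2,v}])\\
&=\lambda\,\Lambda(\theta_1^\Sigma[\Phi^0_{1,v}])=\Lambda(\theta_1^\Sigma[h\Phi^0_{1,v}]).
\end{align*}
Thus $\Lambda(\theta_1^\Sigma[D])=0$. But $\theta_1^\Sigma[D]=\prod_pR_p(\tau_p)\,\theta_1[D]$, so the second part of Proposition \ref{isolate} gives
$$a_n(\theta_1[D]^\pi)=0.$$

This statement no longer involves $\Sigma$, and we may sum it over $\pi$. We get $a_n(\theta_1[D])=0$ for every $P\in\cP$. By (G2) each term of that coefficient vanishes, so $O_1(D)(b)=0$.
\end{proof}

\begin{corollary}\label{even}
Under the same hypotheses, the basic vectors match wherever $\val Q$ is even.
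\end{corollary}

\begin{proof}
Let $f_i=O_i(\Phi_{i,v}^0)$. It vanishes for $|Q|>1$, by \eqref{equiv}. Apply the proposition to the double coset of $\varpi^j\in T_v$, and decompose that coset by the Iwasawa decomposition. For $|Q(b)|=1$, formula \eqref{equiv} gives
$$O_i(h\Phi^0_{i,v})(b)=\sum_{l=0}^jc_l\,f_i(\varpi^lb),$$
with coefficients that do not depend on $i$. The cosets contributing to $c_j$ are those of $n(x)\varpi^j$, with $x\in\oo_v/\varpi^{2j}$, so $c_j\ne0$. Induction on $j$ gives the claim.
\end{proof}

\subsection{The case without unitary exponents}

We prove the fundamental lemma in case (b). Fix a good place $v$, and put
$$f=O_1(\Phi^0_{1,v})-O_2(\Phi^0_{2,v}).$$
Let $T_v$ act on functions as in \eqref{equiv}; this preserves the parity of $\val Q$. Let $R$ be the product of the characteristic polynomials of $\tau_v$ on the two spaces $\cS_{i,v}/\cS_{i,v}^\times$. Then $R(\tau_v)f$ lies in $\mathcal C_v$, and vanishes where $\val Q$ is even, by Corollary \ref{even}. By (N) it vanishes for small $|Q|$, and $R$ has no root of absolute value one.

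Let $b\in\mathfrak B$, with $n=Q(b)$ integral at $v$; otherwise $f(b)=0$ already. Choose data away from $v$ as in the proof of Proposition \ref{hecke}, and put $\varphi=\theta_1[\Phi^0_{1,v}]-\theta_2[\Phi^0_{2,v}]$. These data match on $Q=n$, so
$$w(j):=a_n(\tau_v^j\varphi)=\sum_{Q(b')=n}m(b')P(b')\,(\tau_v^jf)(b')\prod_{u\ne v}O_1(\Phi_{1,u})(b').$$
Thus $w$ satisfies the linear recurrence with characteristic polynomial $R$, for large $j$.

On the other hand, $\varphi$ is a $K_v$-fixed element of $\cA_\kappa$. By \eqref{recursion}, $w$ is an exponential polynomial on $j\ge0$ with bases of absolute value one. Hence $w=0$. Taking $j=0$ and varying $P$, condition (G2) gives $f(b)=0$.

\subsection{The even-dimensional case}

We prove the fundamental lemma in cases (a) and (c). Call $\varphi=\theta_1(P,\Phi_1)-\theta_2(P,\Phi_2)$ an \emph{$S'$-difference} if the data match at $S'\smallsetminus U$ and are basic outside $S'$.

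\begin{lemma}\label{difference}
In cases {\rm (a)} and {\rm (c)}, every $S'$-difference satisfies $a_1(\varphi^\pi)=0$ for all $\pi$.
\end{lemma}

\begin{proof}
In case (a), write $\varphi^\pi=h\varphi$, where $h$ is a linear combination of products of spherical Hecke operators outside $S'$. Proposition \ref{hecke} and \eqref{theta} give $a_1(h\varphi)=0$. In case (c), the data match on $Q=n$ for every $n$ as in Lemma \ref{split}, so that lemma applies.
\end{proof}

Fix a good place $v$, and a small box in $\bb^\circ(k_v)$ on which both $O_i(\Phi^0_{i,v})$ are constant. Choose a box in $\Omega_\infty$. Choose a box in $\Omega_U$ around a point with $Q=1$, so small that on it $Q=s^2$ with $s\in T_U\cap J_U$.

By weak approximation, pick coordinates $b_2,\dots,b_r\in k^\times$ in these boxes. Let $S'\not\ni v$ be a finite set which contains $S$, at least one good place $u$, and every other place besides $v$ where one of these coordinates is not a unit.

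Now pick $b_1=n\in k$ which lies in the boxes, is a non-zero square at each place of $S'\smallsetminus U$, and is integral outside $S'\cup\{v\}$. This is possible. By strong approximation and the compactness of $\adele/k$, the elements satisfying all conditions away from $u$ meet every sufficiently large ball in $k_u$, and the squares contain arbitrarily large balls. We obtain a point $b\in\mathfrak B$.

Let $\varphi$ be an $S'$-difference whose data at $S'\smallsetminus U$ do not vanish at $b$. Write $n=s^2$ in $k_{S'}$, with $s_U\in J_U$. Then $s\varphi$ is again an $S'$-difference, so $a_n(\varphi)=0$ by Lemmas \ref{difference} and \ref{first}. Varying $P$, we get from (G2)
$$\prod_{u'\notin U}O_1(\Phi_{1,u'})(b)=\prod_{u'\notin U}O_2(\Phi_{2,u'})(b).$$
The factors at $S'\smallsetminus U$ agree and are non-zero by choice. Those outside $S'\cup\{v\}$ agree and are non-zero by (P). Hence the factors at $v$ agree. This completes the proof of the first part of Theorem \ref{main}.

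\subsection{Fourier transform and smooth transfer}\label{sstransfer}

Let $\Phi_{1,v},\Phi_{2,v}$ match at a finite $v\notin U$, and let $b\in\mathfrak B$. By the fundamental lemma, they extend to global data which match everywhere, and whose orbital integrals away from $v$ do not vanish at $b$. Then $\theta_1(P,\Phi_1)=\theta_2(P,\Phi_2)$ for all $P$. Apply $g\in H_v$ to this identity. By (G1) and (G2),
$$O_1(g\Phi_{1,v})(b)=O_2(g\Phi_{2,v})(b).$$
This proves the second part.

The elements of $\cS_{i,v}$ which have a match therefore form a subrepresentation. Under (T) it contains $\cS_{i,v}^\times$. So the $n(x)$ act trivially on the quotient, and hence so does $H_v$, which is generated by their conjugates. Every functional on this quotient is then a $T_v$-invariant functional on $\cS_{i,v}/\cS^\times_{i,v}$. Under the hypothesis of the third part, the quotient is zero. \qed

\section{The geometric side: two families}

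\subsection{Linear and unitary periods on $\SO(4r)$}

Let $F$ be a $p$-adic field, $E$ a quadratic \'etale algebra over $F$, and $\xi$ a character of $E^\times$ of finite order. For a hermitian space $W$ of rank $2r$ over $E$, let $G=\operatorname{U}(W)$. Let $V$ be the space of conjugate-linear maps $x:W\to W$ such that the bilinear form $\langle u,xw\rangle$ is alternating. This is the tangent space of a form of $\SO(4r)/\GL(2r)$. For split $E$ it is $\wedge^2F^{2r}\oplus(\wedge^2F^{2r})^*$, with $G=\GL_{2r}$.

The linear map $-x^2$ is self-adjoint for both forms. Its characteristic polynomial is the square of
$$b(X)=X^r-b_1X^{r-1}+\dots+(-1)^rb_r\in F[X],$$
and $Q=b_1$ is the natural quadratic form on $V$. Let $\bb^\circ$ be the set of separable $b$ with $b_1b_r\ne0$. Fix a basis of $\det W$, so that the alternating form has a Pfaffian $\Pf(x)\in E$. Its norm is a constant multiple of $b_r$.

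Put $A=F[X]/(b)$. If $x$ lies above $b$, then $W$ is free of rank one over the quaternion $A$-algebra $D=(A\otimes E)[x]$, where $x^2=-X$. The admissible forms on $W$ are the traces of the $D$-hermitian forms $uc\bar w$, with $c\in A^\times$. Since the reduced norm is surjective, there is exactly one isomorphism class of pairs $(W,x)$ above $b$. Its automorphism group is the norm-one group $M$ of $D$. Give $M$ the measure transferred from $\SL_2(A)$, where $\SL_2(\oo_A)$ has volume one. For $\Phi=(\Phi_W)_W$, define
\begin{equation}\label{orbint}
O_{E,\xi}(\Phi)(b)=\int_{M\backslash G}\Phi_W(g^{-1}xg)\,\xi(\Pf(g^{-1}xg))\,dg.
\end{equation}

Let $\rho=\Ind_E^F\xi$. The space $V$ is hermitian of rank $r(2r-1)$, and $\Pf$ has degree $r$. So \eqref{equiv} holds with
$$\nu(t)=\det\rho(t)^{-r}\,|t|^{r(2r-1)},$$
which depends only on $\rho$.

When $E$ and $\xi$ are unramified, the basic vector $\Phi^0$ lives on the space $W$ that has a self-dual lattice. It is the characteristic function of the $x$ preserving that lattice. We then take the basis of $\det W$ to be integral, and the stabilizer of the lattice to have volume one.

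\begin{theorem}\label{newFL}
Let $E/F$ be a quadratic field extension, with character $\eta$. Compare $O_{E,1}$ with $O_{F\times F,\,(\eta,1)}$.
\begin{enumerate}
\item If $p$ is odd and $E/F$ is unramified, the basic vectors match, for every $r\ge1$.
\item For every $p$, every $E$, and $r\ge2$, matching is preserved by Fourier transform, normalized by Weil indices.
\end{enumerate}
\end{theorem}

\begin{proof}
Twisting $\rho$ by a character $\mu$ multiplies both sides by $\mu(b_r)$, up to a constant on each $W$ which is $1$ for the basic vector. So it changes neither claim. The first claim amounts to saying that $f_{E,\xi}=O_{E,\xi}(\Phi^0)$ depends only on $\rho$, for unramified data and odd $p$. We prove this by induction on $r$. The identity extends by local constancy to $b_1=0$.

If $r=1$, then $V$ is a hermitian line, and $f_{E,\xi}(b)$ is the coefficient of $q^{-s\val b_1}$ in $L(s,\xi)=L(s,\rho)$. Assume now $r\ge2$.

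\emph{Descent.} We have
$$f_{E,\xi}(b)=\sum_{\mathcal L}\frac{\xi(\Pf_{\mathcal L}x)}{\Vol(M_{\mathcal L})},$$
where $\mathcal L$ runs over the $M$-orbits of self-dual, $x$-stable lattices. The sum is empty unless $b$ is integral. For integral $b$, write $b=b'b''$, with $b'$ congruent to a power of $X$ and $b''(0)$ a unit. Every lattice splits orthogonally along this factorization, so $f_{E,\xi}(b)=f_{E,\xi}(b')f_{E,\xi}(b'')$.

Suppose that $b(0)$ is a unit, and let $\oo_b=\oo[X]/(b)$. The norm from $(\oo_b\otimes\oo_E)^\times$ to $\oo_b^\times$ is surjective, so $-X=z\bar z$ for some unit $z$. Then $\sigma=z^{-1}x$ is a conjugate-linear involution. The $x$-stable lattices are exactly the extensions to $\oo_E$ of the $\oo_b$-stable lattices in $W^\sigma$.

The form $\langle u,\sigma w\rangle$ is alternating, so on $W^\sigma$ the hermitian form is alternating and purely imaginary. Multiplying by a unit of trace zero, we identify $W^\sigma$ with $(A^2,\tr_{A/F}\det)$, and $M$ with $\SL_2(A)$. All Pfaffians are units. So $f_{E,\xi}(b)$ is the weighted number of self-dual $\oo_b$-lattices in $A^2$. It is positive and independent of $(E,\xi)$.

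This gives (P). With the induction hypothesis for $b'$, it gives (U).

\emph{Globalization.} Choose $k$ with $k_v=F$, and CM extensions $E_1,E_2$ such that $E_{1,v}=E$ and $E_2$ splits at $v$. Embed $\operatorname{Gal}(E_1E_2/k)$ in $\PGL_2(\CC)$. By Tate's theorem \cite[\S 6]{Serre} it lifts to an Artin representation, which is of the form
$$\rho=\Ind\xi_1=\Ind\xi_2$$
for finite-order Hecke characters $\xi_i$ of $E_i$. At $v$ it is a twist of $1\oplus\eta$. For the first claim, twist $\rho$ and choose $\psi$ so that $v$ is good.

Let $U$ consist of one place split in $E_1E_2$. Put there the same function on both sides, with regular support, whose orbital integral is the characteristic function of a neighborhood $\Omega_U$ of a point with $Q=1$. Let $\Omega_\infty$ be the set of separable polynomials with positive roots. Sum \eqref{thetaint}, with the character $\xi_i\circ\det$, over the totally positive $E_i$-hermitian spaces $W$. Scale the terms to agree with the local measures and the local bases of $\det W$. Only finitely many $W$ contribute for a given $\Phi$.

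By the Hasse--Schilling norm theorem, each $b\in\mathfrak B$ comes from exactly one such pair $(W,x)$. Since $\xi_i(\Pf x)=1$, its contribution is $\Vol([M])P(b)$ times the product of the integrals \eqref{orbint}. The groups $M$ on the two sides are inner forms of each other, are simply connected, and are compact at infinity. So their volumes agree.

The two pairs $(G,V)$ are the same at infinity, so they have the same harmonic polynomials and weights. This proves (G1), and (G2) is Lemma \ref{separate}.

At places split in $E_1E_2$ the two local data coincide. Both claims now follow from case (c) of Theorem \ref{main}.
\end{proof}

\subsection{The non-standard fundamental lemma}

Let $G_1,G_2$ be quasi-split groups over $F$ with isogenous root data. The isogeny identifies the quotients $\mathfrak g_i/\!/G_i$ with one space $\bb$. It also makes the centralizers $T_b$ of corresponding regular semisimple elements isogenous. Define stable orbital integrals by
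$$O_i(\Phi)(b)=\frac{c_i}{L(1,T_b)}\int_{(\mathfrak g_i)_b(F)}\Phi\,\Big|\frac{dX}{db}\Big|,$$
where $(\mathfrak g_i)_b$ is the fiber over $b$. The constant $c_i$ is $q^{\dim G_i}/\#G_i(\mathbb F_q)$ in the unramified case, and is arbitrary otherwise.

\begin{theorem}[Ng\^o, Waldspurger]\label{nonstandard}
The maps $O_1,O_2$ have the same image. If the groups are unramified, and $p$ divides neither the order of the Weyl group nor the degree of the isogeny, then the functions $1_{\mathfrak g_i(\oo)}$ match.
\end{theorem}

\begin{proof}
Use induction on the absolute semisimple rank. The statements are compatible with products and restriction of scalars, and are clear for tori. So we may take the groups absolutely simple and simply connected. In the simply laced types, including rank one, the identification is an isomorphism followed by a scaling, and there is nothing to prove. There remain the split pairs $(B_r,C_r)$, $(F_4,F_4)$ and $(G_2,G_2)$, with $r\ge2$.

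\emph{Descent.} Near a non-zero point of $\bb(F)$, stable orbital integrals are those of the centralizers of the semisimple elements above it. One such centralizer is quasi-split, and the others contribute no further germs, by transfer between inner forms \cite{WaTransfer}. (That case needs no fundamental lemma.) Similarly, at an integral point with non-zero reduction, the orbital integral of the basic function equals that of an unramified centralizer; see \cite{WaTwisted,Ngo}.

On the two sides these centralizers have isogenous root data, and smaller semisimple rank. Induction gives (T) at every place, (U), and the equality in (P). The Kostant section gives the non-vanishing in (P).

A nilpotent orbit $\mathcal O$ contributes an exponent of the form
$$\mu\,|\cdot|^{\frac12(\dim\mathfrak g-\dim\mathcal O)-1},\qquad\mu^2=1.$$
Its real part is at least $\frac r2-1$. This gives (F), and excludes $T_v$-invariant functionals. With Remark \ref{remarkhyp}, it gives (N) for $r\ge3$.

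\emph{Globalization.} Take $k$ of even degree with $k_v=F$. Take forms of the $G_i$ which are compact at infinity and split at all finite places. Normalize the forms $Q$ to agree on $\bb$. The two Lie algebras then have the same dimension and discriminant, so the characters $\nu$ agree.

Let $U=\{u\}$, for a large prime $u$. Let $\Omega_U$ be a small neighborhood of a regular elliptic point with $Q=1$. At $u$, use functions with stable orbital integral $1_{\Omega_U}$, and with equal orbital integrals on the classes within each stable class.

Since $T_b$ is anisotropic at $u$, a non-trivial endoscopic character of $T_b$ remains non-trivial at $u$. So only the stable term survives in the pre-stabilization of \eqref{thetaint} \cite[\S 9]{Kottwitz}. Up to a constant, it has the form \eqref{theta}, where $m(b)$ is $L(1,T_b)$ times the square root of the absolute discriminant at infinity. This factor is the same on both sides.

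The radial part of the Laplacian depends only on $Q$ and the root hyperplanes, so the invariant harmonic polynomials also agree. This proves (G1). Since $-1$ is in the Weyl group, Lemma \ref{separate} gives (G2).

Theorem \ref{main} now applies: case (a) if $r$ is even, and case (b) if $r$ is odd.
\end{proof}

\end{document}
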